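\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\tS}{\widetilde{S}}
\numberwithin{equation}{section}

\begin{document}

\title{Nearby Lagrangians and the surgery obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

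\begin{abstract}
Let $M$ be a closed smooth manifold of dimension $n\geq 5$, with any fundamental group, and let $L\subset T^*M$ be a closed exact Lagrangian. We prove that the projection $L\to M$ is homotopic to a piecewise linear homeomorphism, and that it is homotopic to a diffeomorphism if $n\leq 8$. The proof pairs a twisted generating function of $L$ with its dual. The twisting by quadratic forms cancels, equivariantly for the exchange of the two factors, and the exchange produces a null-cobordism of the surgery kernel. As an application, the cotangent bundle of a fake PL torus is never symplectomorphic to that of the standard torus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension $n$, and let $L\subset T^*M$ be a closed embedded exact Lagrangian, or \emph{nearby Lagrangian}. The projection $\pi:L\to M$ is a simple homotopy equivalence. This was proved by Abouzaid--Kragh \cite{AK}, building on \cite{Ab2,Kr1}. Arnold conjectured that $L$ is Hamiltonian isotopic to the zero-section. A counterexample was recently announced in \cite{OAI}, but that Lagrangian is diffeomorphic to the base, so the weak form of the conjecture remains.

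\begin{problem}\label{problem}
Is $\pi$ homotopic to a diffeomorphism? Is it at least homotopic to a PL homeomorphism?
\end{problem}

Here smooth manifolds carry their Whitehead triangulations.

\begin{thm}[a consequence of Theorem \ref{thm: precise}]\label{thm: main}
Let $L\subset T^*M$ be a nearby Lagrangian, with $n\geq 5$.
\begin{itemize}
\item[(a)] The map $\pi$ is homotopic to a PL homeomorphism.
\item[(b)] If $n\leq 8$, then $\pi$ is homotopic to a diffeomorphism.
\item[(c)] If $L$ has a generating function quadratic at infinity, then $\pi$ is homotopic to a diffeomorphism.
\end{itemize}
\end{thm}

Nothing is assumed about the fundamental group or the orientability of $M$. We do not settle the smooth question for $n\geq 9$. In those dimensions, Theorem \ref{thm: precise} shows that the smooth structure of $L$ is given by a characteristic class of the behavior at infinity of a twisted generating function.

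\begin{cor}\label{cor: cotangent}
Let $M$ and $M'$ be closed connected smooth manifolds of dimension $n\geq5$ with symplectomorphic cotangent bundles. Then $M$ and $M'$ are PL homeomorphic. If $n\leq 8$, they are diffeomorphic.
\end{cor}

\subsection{Motivations and applications}

Surgery theory splits Problem \ref{problem} in two. One first asks whether $\pi$ is normally cobordant to the identity, that is, whether its normal invariant in $[M,G/O]$ vanishes. One then asks for a normal cobordism whose obstruction in the Wall group $L^s_{n+1}(\bZ[\pi_1M])$ is zero.

The earlier results address the first question. For odd-dimensional homotopy spheres, Abouzaid \cite{Ab1} and Ekholm--Kragh--Smith \cite{EKS} showed that $L=\pm M$ modulo boundaries of parallelizable manifolds. For general $M$, Abouzaid, \'Alvarez-Gavela, Courte and Kragh \cite{AACK} proved that the normal invariant has order at most two. See also \cite{AG}, and the Floer-theoretic approach of Porcelli--Smith \cite{PS}. The paper \cite{AACK} is the closest to ours, and its authors note that they know no symplectic constraint on the obstruction in the Wall group. Our argument treats the two questions together.

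Tori show why the second question matters. For each $n\geq5$ there are smooth manifolds which are homeomorphic to $T^n$ and smoothly normally cobordant to it, but not PL homeomorphic to it \cite{HS}, \cite[\S15A]{Wall}. Neither the homeomorphism type nor the normal invariant distinguishes these fake tori from $T^n$. By Theorem \ref{thm: main}, none of them embeds in $T^*T^n$ as an exact Lagrangian.

\subsection{Sketch of the proof of Theorem \ref{thm: main}}

Our argument has a parallel in Jin's paper \cite{Jin}. There the local quantizations of $L$ differ from each other by quadratic forms, and the resulting twist is described by the $J$-homomorphism. In the application at the end of \cite{Jin}, the twist is removed by tensoring with its dual. We work in a finite-dimensional setting, that of the twisted generating functions of Abouzaid, Courte, Guillermou and Kragh \cite{ACGK}.

A twisted generating function consists of local generating functions $f_i$ which differ by quadratic forms. Pairing with the dual means passing to the difference functions $f_i(x,v)-f_i(x,w)$. These glue to a single function $\delta$ on a vector bundle over $M$, and the gluing commutes with the involution $\iota$ exchanging $v$ and $w$. The function $\delta$ is odd for $\iota$. Since $L$ is embedded, the critical set of $\delta$ is a copy of $L$.

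Remove a neighborhood of this copy from a large disc bundle. The zero level of $\delta$ cuts what is left into two halves $V_-$ and $V_+$, which are exchanged by $\iota$. The key step is the following.

\begin{prop}[see Proposition \ref{prop: null}]\label{prop: intro}
Lefschetz duality on $V_+$, composed with $\iota$, defines a null-cobordism of the quadratic surgery kernel of $L\to M$. It is defined simplex by simplex over $M$, and the construction makes sense for any twisted family of tube functions over any finite complex.
\end{prop}

A null-cobordism given over each simplex is a null-homotopy of the normal invariant in $G/\Top$. It therefore determines a smoothing $\xi:M\to\Top/O$. Because $\delta$ has no critical points on $V_-$, the null-cobordism is globally acyclic, and this forces $L$ to be diffeomorphic to the smoothing $M_\xi$.

By the last clause of Proposition \ref{prop: intro}, the class $\xi$ extends over finite subcomplexes of the classifying space of twisted families. That space measures the difference between $G/O$, the fiber of the delooped $J$-homomorphism $BO\to BG$, and the stable $h$-cobordism space of a point. Rognes \cite{Ro1} proved that there is no difference at the prime $2$ through degree $8$. Together with a short argument at the prime $7$, this gives Theorem \ref{thm: main}.

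Several ingredients are borrowed. The involution of a difference function is the source of duality in generating family homology; see \cite{BST}. Quadratic refinements obtained from involutions go back to Browder--Livesay \cite{BL}, and we use the geometric form of the quadratic construction due to Crabb--Ranicki \cite{CR}. The link between generating functions and the Hatcher--Waldhausen map is due to Kragh \cite{Kr2} and to \cite{ACGK}. The pair $(E^+,y)$ below is the twisted derivative of \cite{AACK}. Our contribution is the quadratic null-cobordism and its use to identify the smooth structure of $L$.

\subsection{Organization}

Section \ref{sec: geometry} recalls twisted generating functions and constructs $\delta$. Section \ref{sec: surgery} collects the surgery theory that we need. Section \ref{sec: proof} constructs the null-cobordism and proves the results stated above. Appendix \ref{sec: appendix} contains the transversality arguments.

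\section{Geometry of tubes and odd functions}\label{sec: geometry}

\subsection{Twisted generating functions}

Consider $C^1$ functions $g:\bR^l\to\bR$ which satisfy $g(\lambda v)=\lambda^2g(v)$ for $\lambda\geq0$ and have no critical point except $0$. Such a function is a \emph{tube function} if it can be joined, through such functions, to a nondegenerate quadratic form. The tube functions, for all $l$, form a topological monoid $\cT$ under direct sum. Let $\cQ\subset\cT$ be the submonoid of forms $q(v)=\frac12\langle Qv,v\rangle$ with $Q$ symmetric and orthogonal.

A \emph{twisted family} over a finite complex $P$ consists of a finite ordered open cover $(P_i)$, maps $g_i:P_i\to\cT$, and maps $q_{ij}:P_i\cap P_j\to\cQ$ for $i<j$, such that
\[
g_i\oplus q_{ij}=g_j,\qquad q_{ij}\oplus q_{jm}=q_{im}.
\]
We write $l_i$ for the number of variables of $g_i$. Up to concordance and refinement, twisted families are classified by homotopy classes of maps to the bar construction $B(\cT,\cQ)$ \cite[Proposition A.16]{ACGK}.

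The following existence theorem is proved in \cite{ACGK}. It is translated into the present model in \cite[\S3]{AACK}.

\begin{thm}\label{thm: existence}
Let $L\subset T^*M$ be a nearby Lagrangian. There are a twisted family $(g_i,q_{ij})$ over $M$, with $q_{ij}$ smooth, and smooth\footnote{Smoothness near the fiberwise critical sets would be enough. The function $\delta$ below can be smoothed elsewhere without creating critical points.} functions $f_i:M_i\times\bR^{l_i}\to\bR$ with the following properties.
\begin{itemize}
\item[(i)] $f_i\oplus q_{ij}=f_j$ over $M_i\cap M_j$.
\item[(ii)] The fiber gradient of $f_i-g_i$ is bounded, locally over $M_i$.
\item[(iii)] The map $\partial_vf_i$ is transverse to $0$, and $(x,v)\mapsto(x,\partial_xf_i)$ takes its zero set diffeomorphically onto $\pi^{-1}(M_i)\subset L$.
\end{itemize}
\end{thm}

We call such data a \emph{twisted generating function} of $L$. Fix a form $q_0\in\cQ$ of signature $(1,1)$. Replacing each $f_i$ by $q_0\oplus f_i$ gives another twisted generating function, which we call the \emph{stabilization}.

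\subsection{The classifying space and the $J$-homomorphism}

Let $\cT_\infty$ and $\cQ_\infty$ be the telescopes of $\cT$ and $\cQ$ under $g\mapsto q_0\oplus g$, and put
\[
\fB=B(\cT_\infty,\cQ).
\]
A twisted generating function has a classifying map $t:M\to\fB$.

Each component of $\cQ_\infty$ is a model for $BO$, and each component of $\cT_\infty$ is a model for Waldhausen's stable space of tubes. The inclusion is a bijection on components, and on each of them it is the rigid tube map \cite{ACGK,AACK}. Waldhausen \cite[\S3]{Wa} constructs a map of fibration sequences
\begin{equation}\label{eq: Waldhausen}
\begin{array}{ccccc}
G/O&\longrightarrow&BO&\longrightarrow&BG\\
\downarrow&&\downarrow&&\|\\
\cH&\longrightarrow&(\cT_\infty)_0&\longrightarrow&BG;
\end{array}
\end{equation}
see also \cite[\S3]{AG}. Here $\cH$ is the stable $h$-cobordism space of a point, which is equivalent to $\Omega\Wh^{\mathrm{Diff}}(*)$ \cite{WJR}. The left arrow is the Hatcher--Waldhausen map. We use three facts.
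\begin{itemize}
\item[(H1)] The space $\cH$ is simply connected (Smale, Cerf), and its homotopy groups are finitely generated \cite{Dw}.
\item[(H2)] The map $\pi_i(G/O)\to\pi_i\cH$ is a $2$-primary isomorphism for $i\leq8$ \cite[Theorem 5.6]{Ro1}.
\item[(H3)] For a regular prime $p\geq5$, the groups $\pi_i\Wh^{\mathrm{Diff}}(*)$ have no $p$-torsion for $i<4p-2$ \cite[\S4]{Ro2}.
\end{itemize}
The Lichtenbaum--Quillen conjecture, which is assumed in \cite{Ro2}, is now a theorem of Voevodsky and Rost. We need (H3) only for $p=7$.

\begin{prop}\label{prop: B}
Every map from a finite complex to $\fB$ factors, up to homotopy, through a connected finite complex $B$ with
\[
H^3(B;\bZ/2)=H^7(B;\bZ/28)=H^8(B;\bZ/2)=0.
\]
\end{prop}

\begin{proof}
As in \cite[\S3]{ACGK}, the monoid $\cQ$ acts on $\cT_\infty$ and $\cQ_\infty$ by weak equivalences: adding $q\oplus(-q)$ is homotopic to an iterated stabilization. Hence $B(\cT_\infty,\cQ)$ and $B(\cQ_\infty,\cQ)$ are quasifibrations over $B\cQ$, with fibers $\cT_\infty$ and $\cQ_\infty$. The second space is contractible, being a telescope of copies of $B(\cQ,\cQ)$. Using (\ref{eq: Waldhausen}), we get
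\[
\pi_i\fB\cong\pi_i(\cT_\infty,\cQ_\infty)\cong\pi_i(\cH,G/O).
\]
By (H1), $\fB$ is simply connected with finitely generated homotopy groups. By (H2), $\pi_i\fB$ is finite of odd order for $i\leq 8$.

For $i\leq7$, the groups $\pi_i(G/O)$ and $\pi_i\cH$ vanish after localizing at $7$, except when $i=4$. For $\cH$ this follows from (H2) and (H3). The map $\bZ=\pi_4(G/O)\to\pi_4\cH$ is injective by (H2). So among the groups $\pi_i\fB$ with $i\leq7$, only $\pi_4\fB$ can have $7$-torsion.

Choose a CW model of $\fB$ with finite skeleta. Let $B$ be a skeleton of dimension at least $9$ through which the given map factors. Then $\pi_iB=\pi_i\fB$ for $i\leq8$. By the Hurewicz theorem modulo groups of odd order, $H^i(B;\bZ/2^r)=0$ for $0<i\leq8$. The map $B\to K(\pi_4B,4)$ is $8$-connected after localizing at $7$. For a finite group $A$, the mod $7$ cohomology of $K(A,4)$ below degree $8$ is concentrated in degrees $0$, $4$ and $5$. Therefore $H^7(B;\bZ/7)=0$.
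\end{proof}

\subsection{The difference function}

Let $P$ be a closed smooth manifold or a finite simplicial complex. In the second case, ``smooth'' means smooth over each closed simplex. A subscript $\sigma$ or $\partial\sigma$ denotes the part of a space lying over a simplex $\sigma$ or over its boundary.

\begin{definition}
An \emph{odd tube bundle} over $P$ consists of a Euclidean vector bundle $E^+$ of even rank $k\geq2$ and a function $h$ on $E=E^+\oplus\bR^k$. We write $e=(z,u)$ for a point of $E$, and $\iota(z,u)=(z,-u)$. We require:
\begin{itemize}
\item[(i)] $h$ and its fiber gradient $\nabla h$ are continuous, $h\circ\iota=-h$, $h(\lambda e)=\lambda^2h(e)$ for $\lambda\geq0$, and $\nabla h\neq0$ off the zero-section;
\item[(ii)] on each fiber, $h$ can be deformed through functions satisfying (i) to $\langle Az,u\rangle$, for some linear isometry $A$.
\end{itemize}
An \emph{odd function} on $(E,h)$ is a smooth function $\delta:E\to\bR$ such that $\delta\circ\iota=-\delta$ and $|\nabla\delta-\nabla h|=o(|e|)$, uniformly as $|e|\to\infty$.
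\end{definition}

For an odd function $\delta$, put
\[
y:E^+\to\bR^k,\quad y(z)=\partial_u\delta(z,0),\qquad\Lambda=y^{-1}(0)\subset E^+\subset E.
\]
Since $h$ vanishes on $E^+$, we have $\partial_uh(z,0)\neq0$ for $z\neq0$. So $y$ is proper, and by (ii) it has degree $\pm1$ on each fiber. We orient $E^+$ so that the degree is $1$. The pair $(E^+,y)$ is then a vector bundle with a fiber homotopy trivialization, and it is classified by a map $P\to G/O$.

\begin{lemma}\label{lemma: difference}
\begin{itemize}
\item[(a)] A twisted family over $P$ and an even integer $k\geq\max(2,l_i)$ determine an odd tube bundle, compatibly with restriction and refinement.
\item[(b)] A twisted generating function of $L$ determines an odd function $\delta$ on this bundle. The map $y$ is transverse to $0$, the projection $\Lambda\to M$ is identified with $\pi:L\to M$, and $\delta$ has no critical point outside $\Lambda$.
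\end{itemize}
\end{lemma}

\begin{proof}
(a) Over $P_i$, take $E^+=\bR^{l_i}\times\bR^{k-l_i}$ with coordinates $(z,z')$. Split $\bR^k$ in the same way, with coordinates $(u,u')$. Set
\begin{equation}\label{eq: h}
h_i=g_i(z+u/2)-g_i(z-u/2)+\langle z',u'\rangle.
\end{equation}
For $q(v)=\frac12\langle Qv,v\rangle$ we have
\begin{equation}\label{eq: cancel}
q(z+u/2)-q(z-u/2)=\langle Qz,u\rangle.
\end{equation}
Thus $h_j$ is the composite of $h_i$ with the map which is
\[
\mathrm{id}_{l_i}\oplus Q_{ij}\oplus\mathrm{id}_{k-l_j}
\]
on $E^+$ and the identity on $\bR^k$. These maps are orthogonal and commute with $\iota$. They form a cocycle because $Q_{ij}\oplus Q_{jm}=Q_{im}$. This defines $E^+$ and $h$.

In the variables $v=z+u/2$, $w=z-u/2$ and $(z',u')$, the function (\ref{eq: h}) is a direct sum of three homogeneous functions with no critical point except $0$. This gives (i). Deforming $g_i$ to an element of $\cQ$ and using (\ref{eq: cancel}) gives (ii).

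(b) Define $\delta$ by (\ref{eq: h}), with $f_i$ in place of $g_i$. The same gluing applies, and Theorem \ref{thm: existence}(ii) gives the condition at infinity. Over $M_i$ we have $y=(\partial_vf_i(x,z),z')$, which proves the claims about $y$ and $\Lambda$.

At a critical point of $\delta$ we have $z'=u'=0$, both $v$ and $w$ are fiberwise critical for $f_i$, and $\partial_xf_i(x,v)=\partial_xf_i(x,w)$. By Theorem \ref{thm: existence}(iii), this forces $v=w$. So the point lies in $\Lambda$.
\end{proof}

\subsection{Cutting along the zero level}\label{subsec: cutting}

An odd function over a simplicial complex is \emph{generic} if the following hold for every simplex $\sigma$:
\begin{itemize}
\item[(G1)] $0$ is a regular value of $y$ on $E^+_\sigma$;
\item[(G2)] $0$ is a regular value of $\delta$ on $E_\sigma\setminus\Lambda_\sigma$.
\end{itemize}
The next lemma is proved in Appendix \ref{sec: appendix}.

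\begin{lemma}\label{lemma: generic}
\begin{itemize}
\item[(a)] The function of Lemma \ref{lemma: difference}(b) is generic for some smooth triangulation of $M$.
\item[(b)] Given an odd tube bundle over a finite simplicial complex $P$, any generic odd function over a subcomplex extends to a generic odd function over $P$.
\end{itemize}
\end{lemma}

Let $\delta$ be generic. Put
\[
\tilde y(z,u)=\int_0^1\partial_u\delta(z,su)\,ds,\qquad a=\frac{\tilde y+u}{2},\qquad b=\frac{\tilde y-u}{2}.
\]
The map $\tilde y$ is $\iota$-invariant and restricts to $y$ on $E^+$. Hence $\iota$ exchanges $a$ and $b$, and
\[
\delta=\langle\tilde y,u\rangle=|a|^2-|b|^2.
\]
The zero set of $(a,b)$ is $\Lambda$. By (G1), the map $(a,b)$ is a submersion near $\Lambda_\sigma$ on each $E_\sigma$. For small $\epsilon$, the set
\[
N=\{|a|\leq\epsilon,\ |b|\leq\epsilon\}
\]
is therefore a compact tubular neighborhood of $\Lambda$. Choose an invariant connection for $(a,b)$, by induction over the simplices, and transport along rays. This gives an equivariant trivialization $N\cong\Lambda\times D^k\times D^k$ which takes each $N_\sigma$ to $\Lambda_\sigma\times D^k\times D^k$. Let
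\[
N_-=N\cap\{|b|=\epsilon\},\qquad N_+=N\cap\{|a|=\epsilon\}.
\]

For a large radius $\rho$, put
\begin{gather*}
X=\{|e|\leq\rho\},\qquad X_\pm=\{|e|=\rho,\ \pm\delta\geq0\},\\
V_\pm=\overline{X\setminus N}\cap\{\pm\delta\geq0\},\qquad Z=V_-\cap V_+.
\end{gather*}
The involution exchanges the subscripts $+$ and $-$. Its fixed set $X^\iota=X\cap E^+$ lies in $N\cup Z$, and $V_\pm\cap N=N_\pm$.

\begin{lemma}\label{lemma: cutting}
For $\rho$ large enough, the following hold.
\begin{itemize}
\item[(a)] Over each simplex, the inclusion $(X^\iota,X^\iota\cap X_-)\subset(X,X_-)$ is a homotopy equivalence of pairs.
\item[(b)] $V_{+,\sigma}$ is a compact oriented manifold with corners of dimension $\dim\sigma+2k$. Its boundary is $X_{+,\sigma}\cup Z_\sigma\cup N_{+,\sigma}\cup V_{+,\partial\sigma}$.
\item[(c)] For the function of Lemma \ref{lemma: difference}(b), the inclusion $X_-\subset V_-$ is a simple homotopy equivalence.
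\end{itemize}
\end{lemma}

\begin{proof}
Euler's identity says that $\langle\nabla h(e),e\rangle=2h(e)$. It has two consequences on the unit sphere of a fiber. First, $0$ is a regular value of the restriction of $h$. Second, at points where $h\leq0$, the vector $\nabla h(e)$ is not a nonnegative multiple of $e$. Both conditions are $C^1$-open, and $\rho^{-2}\delta(\rho\,\cdot)$ converges to $h$ in the fiberwise $C^1$ topology on the unit disc bundle. So both hold for $\delta$ on the spheres of radius $\rho$, once $\rho$ is large. With (G2) and the normal form on $N$, the first condition gives (b).

For (a), note that $X_-\to P$ is a fiber bundle. It suffices to show that, in one fiber, the fixed sphere includes into $X_-$ as a homotopy equivalence. Deform $\rho^{-2}\delta(\rho\,\cdot)$ linearly to $h$, and then to $\langle Az,u\rangle$. On the unit sphere, the sets where these functions are nonpositive vary by an isotopy, and they all contain the fixed sphere. For the last function the set is $\{|a|\leq|b|\}$. It deformation retracts to $\{a=0\}$, and the retraction maps the fixed sphere $\{a=b\}$ homeomorphically onto $\{a=0\}$.

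For (c), choose a vector field on $V_-$ along which $\delta$ strictly decreases, which points out of $V_-$ along $X_-$, and which points into $V_-$ along $N_-$. These conditions are convex, so it is enough to satisfy them at each point. Along $X_-$ this is possible by the second condition above. Along $N_-$ one can use $b\,\partial_b-a\,\partial_a$. Elsewhere it is possible because $\delta$ has no critical point on $V_-$.

The field points inward along $Z$. By compactness, each trajectory runs from $Z\cup N_-$ to $X_-$ in finite time. The flow therefore gives a homeomorphism
\[
V_-\cong\{(x,s):x\in X_-,\ 0\leq s\leq\ell(x)\},
\]
where $\ell\geq0$ is continuous and vanishes exactly on $\partial X_-$. After rescaling $s$ we may take $\ell$ to be PL, and then the right side collapses to $X_-$. Whitehead torsion is a topological invariant \cite{Ch}, so (c) follows.
\end{proof}

\section{Families of quadratic Poincar\'e complexes}\label{sec: surgery}

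\subsection{Families and null-cobordisms}\label{subsec: families}

All chain complexes are free over $\bZ$ and chain equivalent to finite ones, with no restriction on degrees. We write $(C\otimes C)_{h\bZ/2}$ for the homotopy orbits of the exchange of factors. The \emph{symmetrization} of a chain in this complex is its image in $C\otimes C$ under the transfer. A class in $H_m(C\otimes D)$ is a \emph{duality} if slant product with it is an isomorphism $H^*(C)\to H_{m-*}(D)$.

Let $P$ be a finite simplicial complex with ordered vertices. A \emph{system} over $P$ assigns a complex $C_\sigma$ to each simplex and compatible maps $C_\tau\to C_\sigma$ to faces. We require that
\[
C_{\partial\sigma}:=\varinjlim_{\tau<\sigma}C_\tau\longrightarrow C_\sigma
\]
be split injective in each degree. For a collection of chains $c_\sigma$, we write $c_{\partial\sigma}=\sum_j(-1)^jc_{\partial_j\sigma}$.

\begin{definition}
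A \emph{quadratic family} $(C,\psi)$ is a system $C$ with chains $\psi_\sigma\in(C_\sigma\otimes C_\sigma)_{h\bZ/2}$ of degree $\dim\sigma$. We require that $d\psi_\sigma=\psi_{\partial\sigma}$, and that the symmetrization of $\psi_\sigma$ give a duality in $(C_\sigma/C_{\partial\sigma})\otimes C_\sigma$.

A \emph{null-cobordism} $(D,\chi)$ of $(C,\psi)$ is a system $D\supset C$, such that $D/C$ is again a system, with chains $\chi_\sigma\in(D_\sigma\otimes D_\sigma)_{h\bZ/2}$ of degree $\dim\sigma+1$. We require that
\begin{equation}\label{eq: chi}
d\chi_\sigma=\psi_\sigma-\chi_{\partial\sigma},
\end{equation}
and that the symmetrization of $\chi_\sigma$ give a duality in
\begin{equation}\label{eq: duality}
\big(D_\sigma/(C_\sigma+D_{\partial\sigma})\big)\otimes D_\sigma.
\end{equation}
\end{definition}

A \emph{normal family} over $P$ assigns to each simplex a degree one normal map of topological manifolds $\Lambda_\sigma\to\sigma$, compatibly with faces.

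We use the following form of the theory of Sullivan, Wall, Quinn and Ranicki. See \cite{Qu}, \cite[Essay V]{KS}, \cite{Ra1}, \cite[\S\S13, 16, 18 and Appendix A]{Ra3} and \cite{LM}, together with \cite{FQ} for dimension four.

\begin{itemize}
\item[(S1)] Quadratic families over simplices form a Kan $\Delta$-set $\bL$ with $\pi_i\bL=L_i(\bZ)$. A quadratic family over $P$ is a map $P\to\bL$, and a null-cobordism is a null-homotopy of this map.

\item[(S2)] Normal families over simplices form a Kan $\Delta$-set $\cN\simeq G/\Top$. Suppose that $(E^+,y)$ represents a map $P\to G/O$ and satisfies (G1). Then the family $\Lambda_\sigma=y^{-1}(0)_\sigma$ represents the composite $P\to G/O\to G/\Top$.

\item[(S3)] The quadratic kernel defines a map $\kappa:\cN\to\bL$, which is an equivalence onto the base component. Here the auxiliary choices in the kernel, which form a contractible space, are included in the simplices of $\cN$.

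\item[(S4)] Let $P$ be a triangulated compact connected $m$-manifold. For a system $C$, let $A(C)$ be the colimit of its pullback to the universal cover. This $\bZ[\pi_1P]$-complex has a preferred simple homotopy type, and a map which is an equivalence over each simplex induces a simple equivalence.

A quadratic family glues to an $m$-dimensional simple quadratic Poincar\'e pair on $A(C)$, for the involution given by the orientation character. A null-cobordism glues to a null-cobordism of this pair. The kernel of a normal family glues to the quadratic kernel of $\bigcup\Lambda_\sigma\to P$. If this map is a simple homotopy equivalence over $\partial P$, its kernel represents Wall's obstruction in $L^s_m(\bZ[\pi_1P])$.
\end{itemize}

\subsection{The quadratic kernel}\label{subsec: kernel}

We need a formula for the kernel of the family in (S2). It is Ranicki's spectral quadratic construction \cite[\S7.3]{Ra2}, applied to the Pontryagin--Thom map, in the geometric form of \cite{CR}.

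Write $\tS$ for reduced singular chains. The shuffle map $\tS(Q)\otimes\tS(Q)\to\tS(Q\wedge Q)$ is a natural equivariant quasi-isomorphism. Chains satisfying the equations of Subsection \ref{subsec: families} lift along it up to homology, by induction over the simplices. We may therefore specify them in $\tS(Q\wedge Q)$.

Let $E^+$ have even rank $k$, and let $T$ be its Thom space. Let
\[
F:T\longrightarrow\Lambda_+\wedge S^k
\]
be the collapse onto the tubular neighborhood of $\Lambda$ framed by $y$, and let $Q$ be the mapping cone of $F$. The complexes of the kernel are
\[
C_\sigma=\Sigma^{-k}\tS(Q_\sigma).
\]
Since $k$ is even, the shift does not affect the exchange of factors.

Let $S^k_-$ be $\bR^k\cup\{\infty\}$ with the involution $u\mapsto-u$. The fixed set of $T\wedge S^k_-$ is $T$. Put
\[
\Gamma=(T\wedge S^k_-)\cup\Cone(T).
\]
Consider the equivariant map
\begin{equation}\label{eq: Hopf}
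T\wedge S^k_-\xrightarrow{F\wedge1}\Lambda_+\wedge S^k\wedge S^k_-\longrightarrow(\Lambda_+\wedge S^k)\wedge(\Lambda_+\wedge S^k)\longrightarrow Q\wedge Q,
\end{equation}
whose middle arrow is $(\lambda,v,u)\mapsto(\lambda,v-u)\wedge(\lambda,v+u)$. On the fixed set it is the diagonal of $T\to Q$. So it extends, by the diagonal of $\Cone(T)\to Q$, to an equivariant map
\[
H:\Gamma\longrightarrow Q\wedge Q.
\]

Collapsing the cone makes the action on $\Gamma$ free away from the base point. Hence the homology of $\tS(\Gamma_\sigma/\Gamma_{\partial\sigma})_{h\bZ/2}$ is the Borel--Moore homology of
\[
E^+|_{\mathrm{int}\,\sigma}\times\big((\bR^k\setminus0)/\pm1\big).
\]
This is a connected oriented manifold of dimension $\dim\sigma+2k$. By induction over the simplices, choose chains
\[
c_\sigma\in\tS(\Gamma_\sigma)_{h\bZ/2},\qquad dc_\sigma=c_{\partial\sigma},
\]
which represent the fundamental classes. The choice is unique up to homology, since the homology vanishes in higher degrees. The quadratic kernel is $(C,\psi)$, with $\psi_\sigma=H_*c_\sigma$.

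\subsection{From null-cobordisms to smoothings}\label{subsec: smoothings}

Let $(E^+,y)$ represent $\nu:P\to G/O$ and satisfy (G1). Let $(D,\chi)$ be a null-cobordism of its kernel. By (S1)--(S3), it determines a null-homotopy of the image of $\nu$ in $G/\Top$. Hence it determines a lift
\[
\Xi(D,\chi):P\longrightarrow\Top/O
\]
of $\nu$. This lift is compatible with restriction to subcomplexes.

Let $M$ be a closed smooth manifold of dimension $n\geq5$. We recall the main statements of smoothing theory \cite[Essays IV and V]{KS}. A class $\xi\in[M,\Top/O]$ determines a smooth structure $M_\xi$ on the topological manifold $M$. The image of $\xi$ in $G/O$, together with its null-homotopy in $G/\Top$, is the normal invariant of $\mathrm{id}:M_\xi\to M$, together with the null-homotopy which expresses that this map is a homeomorphism. If $\xi=0$, the map is isotopic to a diffeomorphism. If the image of $\xi$ in $[M,\Top/\PL]=H^3(M;\bZ/2)$ is zero, the map is isotopic to a PL homeomorphism.

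\begin{prop}\label{prop: recognition}
Let $M$ be connected and smoothly triangulated, with $n\geq5$. Let $(E^+,y)$ be smooth over $M$ and satisfy (G1). Suppose that $f:\Lambda\to M$ is a simple homotopy equivalence. Let $(D,\chi)$ be a null-cobordism of the kernel such that $A(D)$ is acyclic with zero Whitehead torsion. Then $f$ is homotopic to a diffeomorphism $\Lambda\to M_\xi$, where $\xi=\Xi(D,\chi)$.
\end{prop}

\begin{proof}
The null-homotopy in $\cN$ which defines $\xi$ is a normal family $W$ over $M\times[0,1]$, running from $f$ to the identity. Its image under $\kappa$ is homotopic, relative to the ends, to the null-homotopy given by $(D,\chi)$. In other words, the kernel $C_W$ of $W$ has a null-cobordism which is $(D,\chi)$ over $M\times0$ and is acyclic over each simplex of $M\times1$.

Glue these data by (S4). We obtain a simple quadratic Poincar\'e pair of dimension $n+2$ over $\bZ[\pi_1M]$. Up to simple equivalence, its boundary is
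\[
A(C_W)\cup_{A(C)}A(D),
\]
where $C$ is the kernel of $f$. By hypothesis, $A(C)$ and $A(D)$ are acyclic with zero torsion. So this boundary represents the surgery obstruction of $W\to M\times[0,1]$. That obstruction is therefore zero in $L^s_{n+1}(\bZ[\pi_1M])$.

By the definition of $\xi$, there is a homotopy in $G/O$ from $\nu$ to the normal invariant of $M_\xi$ whose image in $G/\Top$ is represented by $W$. Smooth transversality turns it into a smooth normal cobordism $W'$ from $\Lambda$ to $M_\xi$. The maps $W'$ and $W$ have the same topological normal invariant relative to the boundary, so they have the same surgery obstruction.

Since $n+1\geq6$, Wall's theorem \cite[Theorem 3.2]{Wall} lets us make $W'$ into a smooth $s$-cobordism by surgery on its interior, keeping the map to $M$. The $s$-cobordism theorem completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{sec: proof}

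We deduce Theorem \ref{thm: main} from the following statement.

\begin{thm}\label{thm: precise}
Let $L\subset T^*M$ be a nearby Lagrangian, with $n\geq5$. Let $t:M\to\fB$ classify a twisted generating function of $L$. Suppose that $t$ is homotopic to a composite
\[
M\overset{\varphi}{\longrightarrow}B\longrightarrow\fB
\]
with $B$ a finite complex. Then there is a map $\Xi:B\to\Top/O$ such that $\pi$ is homotopic to a diffeomorphism $L\to M_{\Xi\circ\varphi}$.
\end{thm}

\begin{remark}
The map $\Xi$ is built from a twisted family over $B$, with no reference to symplectic geometry. If these maps were always null-homotopic, Problem \ref{problem} would have a positive answer for all $n\geq5$. Our vanishing argument stops at $n=8$, because $\pi_9\fB$ has $2$-torsion by the calculations of \cite{Ro1}.
\end{remark}

\subsection{A null-cobordism arising from the involution}

We use the notation of Subsection \ref{subsec: cutting}.

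\begin{prop}\label{prop: null}
Let $\delta$ be a generic odd function over a finite simplicial complex $P$. The quadratic kernel of $(E^+,y)$ has a null-cobordism $(D,\chi)$ for which there are equivalences
\begin{equation}\label{eq: D}
D_\sigma\simeq\Sigma^{1-k}\,\tS(V_{-,\sigma}/X_{-,\sigma}),
\end{equation}
natural in $\sigma$.
\end{prop}

\begin{proof}
\emph{Step 1: three mapping cones.}
We have $X^\iota/(X^\iota\cap X_-)=T$ and $X/(X_-\cup X_+)=T\wedge S^k_-$. Note that $N/N_-=(N\cup V_-)/V_-$ and that $X^\iota\subset N\cup V_-$. So inclusions and quotients give a commutative square
\[
\begin{array}{ccc}
T&\longrightarrow&X/X_-\\
\downarrow&&\downarrow\\
N/N_-&\longrightarrow&X/V_-.
\end{array}
\]
Let $Q^X$, $Q^N$ and $Q^D$ be the mapping cones of the maps from $T$ to $X/X_-$, to $N/N_-$ and to $X/V_-$. Then $Q^N\subset Q^D$, and there is a cofibration sequence
\begin{equation}\label{eq: cofibration}
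V_-/X_-\longrightarrow Q^X\longrightarrow Q^D.
\end{equation}
By Lemma \ref{lemma: cutting}(a), each $Q^X_\sigma$ is contractible. Put $D_\sigma=\Sigma^{-k}\tS(Q^D_\sigma)$. Then (\ref{eq: D}) follows from (\ref{eq: cofibration}).

\emph{Step 2: the equivariant maps.}
Define
\[
H^X:\Gamma\longrightarrow Q^X\wedge Q^X
\]
by $e\mapsto e\wedge\iota e$ on $X$, and by the diagonal on $\Cone(T)$. This is well defined: if $e\in X_-\cup X_+$, then one of $e$ and $\iota e$ lies in $X_-$.

Define $H^N:\Gamma\to Q^N\wedge Q^N$ by the same formulas on $N$ and on $\Cone(T)$, sending $V_-\cup V_+$ to the base point. This is continuous: if $e\in N_-\cup N_+$, then one of $e$ and $\iota e$ lies in $N_-$.

Both maps are equivariant. If $e\in V_-\cup V_+$, then one of $e$ and $\iota e$ lies in $V_-$. Therefore the square
\begin{equation}\label{eq: square}
\begin{array}{ccc}
\Gamma&\overset{H^X}{\longrightarrow}&Q^X\wedge Q^X\\
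{\scriptstyle H^N}\downarrow&&\downarrow\\
Q^N\wedge Q^N&\longrightarrow&Q^D\wedge Q^D
\end{array}
\end{equation}
commutes strictly.

\emph{Step 3: the map $H^N$ computes the kernel.}
The projection $(\lambda,a,b)\mapsto(\lambda,b)$ is a homotopy equivalence $N/N_-\to\Lambda_+\wedge S^k$. Since $b=y/2$ on $E^+$, its composite with $T\to N/N_-$ is the collapse $F$. So it induces an equivalence $Q^N\to Q$ over each simplex.

Under this equivalence, $H^N$ is given on $N$ by
\[
(\lambda,a,b)\longmapsto\Big(\lambda,\frac{\tilde y-u}{2}\Big)\wedge\Big(\lambda,\frac{\tilde y+u}{2}\Big).
\]
This is the formula (\ref{eq: Hopf}), with $F\wedge1$ replaced by the collapse onto $N$. These two maps are collapses onto equivariant tubular neighborhoods of $\Lambda$ in $E$. The neighborhoods agree in $E^+$, and their framings agree up to a rescaling of $u$. By uniqueness of tubular neighborhoods, the two collapses are equivariantly homotopic relative to $T$, compatibly with the simplices. Hence the quadratic kernel is represented by
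\[
C_\sigma=\Sigma^{-k}\tS(Q^N_\sigma),\qquad\psi_\sigma=H^N_*c_\sigma.
\]

\emph{Step 4: the chains $\chi_\sigma$.}
The complexes $\tS(Q^X_\sigma\wedge Q^X_\sigma)_{h\bZ/2}$ are acyclic. By induction over the simplices, choose chains $\chi'_\sigma$ in them with
\begin{equation}\label{eq: chi prime}
d\chi'_\sigma=H^X_*c_\sigma-\chi'_{\partial\sigma}.
\end{equation}
This is possible because the right side is a cycle, by the equations already solved over $\partial\sigma$. Let $\chi_\sigma$ be the image of $\chi'_\sigma$ in $\tS(Q^D_\sigma\wedge Q^D_\sigma)_{h\bZ/2}$. By (\ref{eq: square}), it satisfies (\ref{eq: chi}).

\emph{Step 5: duality.}
Fix $\sigma$ and drop it from the notation. A subscript $\partial$ denotes the part over $\partial\sigma$. Up to the shift, the first factor in (\ref{eq: duality}) is equivalent to the chain complex of
\[
R=Q^D/(Q^N\cup Q^D_\partial)=X/(N\cup V_-\cup X_\partial)=V_+/(Z\cup N_+\cup V_{+,\partial}).
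\]
We must show that the class $\omega\in\widetilde H_*(R\wedge Q^D)$ given by the symmetrization of $\chi$ is a duality. Since $Q^X$ is contractible, (\ref{eq: cofibration}) identifies $Q^D$ with the suspension of $V_-/X_-$. So it is equivalent to show that the image
\[
\partial\omega\in\widetilde H_*\big(R\wedge(V_-/X_-)\big)
\]
of $\omega$ under the connecting homomorphism is a duality.

To compute $\partial\omega$, lift $\omega$ to a chain on $R\wedge Q^X$ by pushing forward the symmetrization of $\chi'$. The terms over $\partial\sigma$ in (\ref{eq: chi prime}) vanish in $R\wedge Q^X$. So the boundary of the lift is the image of the transfer of $c$ under
\[
\Gamma\overset{H^X}{\longrightarrow}Q^X\wedge Q^X\longrightarrow R\wedge Q^X.
\]
This map sends $\Cone(T)$, $N$ and $V_-$ to the base point. Since $\iota V_+=V_-$, it factors as
\[
\Gamma\longrightarrow V_+/\partial V_+\xrightarrow{\ e\,\mapsto\,e\wedge\iota e\ }R\wedge(V_-/X_-)\subset R\wedge Q^X.
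\]
The transfer of $c$ represents the fundamental class of the interior of $X\setminus X^\iota$. The first arrow therefore takes it to the fundamental class $[V_+]$. So $\partial\omega$ is the image of $[V_+]$ under $e\mapsto e\wedge\iota e$.

Slant product with this class is the composite
\[
H^*(V_+,\,Z\cup N_+\cup V_{+,\partial})\xrightarrow{\ \cap[V_+]\ }H_*(V_+,X_+)\overset{\iota_*}{\longrightarrow}H_*(V_-,X_-).
\]
The first arrow is an isomorphism, by Lemma \ref{lemma: cutting}(b) and Lefschetz duality. The second is induced by a homeomorphism. Thus $\omega$ is a duality.
\end{proof}

\subsection{The smooth structure of a nearby Lagrangian}

\begin{proof}[Proof of Theorem \ref{thm: precise}]
Replace $B$ by the mapping cylinder of $\varphi$. Then $M\subset B$, and $t$ extends over $B$. By compactness, the extension lies in a finite stage of the telescope. So, after stabilizing the twisted generating function finitely many times, its twisted family extends over $B$.

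Choose $k$ even and large. By Lemma \ref{lemma: difference}, we get an odd tube bundle over $B$, and an odd function $\delta$ over $M$ with $\Lambda=L$. By Lemma \ref{lemma: generic}(a), there is a smooth triangulation of $M$ for which $\delta$ is generic. After a homotopy equivalence relative to $M$, we may assume that $B$ is a finite simplicial complex containing this triangulation as a subcomplex. By Lemma \ref{lemma: generic}(b), $\delta$ extends to a generic odd function over $B$.

Proposition \ref{prop: null} gives a null-cobordism $(D,\chi)$ over $B$. Let
\[
\Xi=\Xi(D,\chi):B\longrightarrow\Top/O
\]
be the lift defined in Subsection \ref{subsec: smoothings}.

Now restrict everything to $M$. Triangulate $(V_-,X_-)$ so that the parts over simplices are subcomplexes. By (\ref{eq: D}) and (S4), the complex $A(D|_M)$ is simply equivalent to a shift of the simplicial chain complex of $(V_-,X_-)$ with coefficients in $\bZ[\pi_1M]$. By Lemma \ref{lemma: cutting}(c), it is acyclic with zero torsion. The map $\pi$ is a simple homotopy equivalence by \cite{AK}. So Proposition \ref{prop: recognition} applies, and $\pi$ is homotopic to a diffeomorphism $L\to M_{\Xi|_M}$.
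\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Choose a twisted generating function by Theorem \ref{thm: existence}. Factor its classifying map through a complex $B$ as in Proposition \ref{prop: B}. Let $\xi=\Xi\circ\varphi$ be the class given by Theorem \ref{thm: precise}.

(a) The image of $\xi$ in $H^3(M;\bZ/2)$ is pulled back from $H^3(B;\bZ/2)=0$. So $\mathrm{id}:M_\xi\to M$ is isotopic to a PL homeomorphism.

(b) The space $\Top/O$ is simply connected. Its nonzero homotopy groups in degrees at most $8$ are
\[
\pi_3=\bZ/2,\qquad\pi_7=\bZ/28,\qquad\pi_8=\bZ/2;
\]
see \cite{KM} and \cite[Essay V]{KS}. By Proposition \ref{prop: B} and obstruction theory, $\Xi$ lifts to the $8$-connected cover of $\Top/O$. If $n\leq8$, it follows that $\xi=0$. So $\mathrm{id}:M_\xi\to M$ is isotopic to a diffeomorphism.

(c) After a fiberwise linear change of coordinates, a generating function quadratic at infinity is a twisted generating function with one chart and with $g_1$ valued in $\cQ$. Its classifying map factors through the contractible space $B(\cQ,\cQ)$. Apply Theorem \ref{thm: precise} with $B$ a point.
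\end{proof}

\subsection{An application: proof of Corollary \ref{cor: cotangent}}

\begin{proof}[Proof of Corollary \ref{cor: cotangent}]
Let $\Phi:T^*M'\to T^*M$ be a symplectomorphism, and let $\lambda'$ and $\lambda$ be the Liouville forms. The form $\Phi^*\lambda-\lambda'$ is closed, so it is cohomologous to the pullback of a closed $1$-form $\alpha$ on $M'$. Then $\Phi^*\lambda$ is exact on the graph of $-\alpha$. The image of this graph under $\Phi$ is a nearby Lagrangian in $T^*M$ diffeomorphic to $M'$. Now apply Theorem \ref{thm: main}.
\end{proof}

\appendix

\section{Generic odd functions}\label{sec: appendix}

\begin{proof}[Proof of Lemma \ref{lemma: generic}]
(a) By Lemma \ref{lemma: difference}(b), both $\Lambda$ and $\delta^{-1}(0)\setminus\Lambda$ are smooth manifolds, cut out transversely by $y$ and by $\delta$. Conditions (G1) and (G2) say that every simplex is transverse to their projections to $M$. Start with any smooth triangulation. By parametric transversality, both conditions hold after moving it by a generic small diffeomorphism of $M$.

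(b) We extend over one simplex $\sigma$ at a time. First extend the smooth structure of $E^+$ from $\partial\sigma$ to $\sigma$. Next extend $\delta-h$ over $\sigma$, using a collar of $\partial\sigma$ and a cutoff function on $\sigma$. Approximate the resulting extension of $\delta$, relative to $\partial\sigma$, by a smooth function whose fiber gradient differs from it by at most $1$. Replacing $\delta$ by $\frac12(\delta-\delta\circ\iota)$ then gives an odd function over $\sigma$.

Condition (G1) holds near $\partial\sigma$, because it is open and $y$ is proper. To achieve it everywhere, add to $\delta$ a function
\[
\beta(|u|)\,\langle\eta(z),u\rangle.
\]
Here $\beta$ is a compactly supported cutoff equal to $1$ near $0$, and $\eta:E^+_\sigma\to\bR^k$ is compactly supported over the interior of $\sigma$. This replaces $y$ by $y+\eta$, which is transverse to $0$ for a generic small $\eta$.

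Now consider the critical points of $\delta|_{E_\sigma}$ which have value $0$ and lie outside $\Lambda_\sigma$. There are none near $\Lambda_\sigma$, where $\delta=|a|^2-|b|^2$ and $(a,b)$ is a submersion. There are none on the rest of the fixed set, where $\partial_u\delta=y\neq0$. There are none near infinity, where $\nabla\delta\neq0$, and none over $\partial\sigma$, by hypothesis. So these points form a compact set over the interior of $\sigma$, on which $\iota$ acts freely.

Near this set, $\delta$ descends to a section of a real line bundle over the manifold $(E_\sigma\setminus E^+_\sigma)/\iota$. A small perturbation, supported near the set, makes this section transverse to zero. It achieves (G2) and does not change $y$.
\end{proof}

\begin{thebibliography}{AACK}

\bibitem[Ab1]{Ab1} M. Abouzaid, \emph{Framed bordism and Lagrangian embeddings of exotic spheres}, Ann. of Math. 175 (2012).

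\bibitem[Ab2]{Ab2} M. Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class are homotopy equivalent}, Invent. Math. 189 (2012).

\bibitem[AACK]{AACK} M. Abouzaid, D. \'Alvarez-Gavela, S. Courte and T. Kragh, \emph{Normal invariant of nearby Lagrangians via twisted derivative}, arXiv:2505.12515.

\bibitem[ACGK]{ACGK} M. Abouzaid, S. Courte, S. Guillermou and T. Kragh, \emph{Twisted generating functions and the nearby Lagrangian conjecture}, Duke Math. J. 174 (2025).

\bibitem[AK]{AK} M. Abouzaid and T. Kragh, \emph{Simple homotopy equivalence of nearby Lagrangians}, Acta Math. 220 (2018).

\bibitem[AG]{AG} D. \'Alvarez-Gavela, \emph{Framed bordism of Lagrangian homotopy spheres via generating functions}, arXiv:2606.02409.

\bibitem[BST]{BST} F. Bourgeois, J. Sabloff and L. Traynor, \emph{Lagrangian cobordisms via generating families: construction and geography}, Algebr. Geom. Topol. 15 (2015).

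\bibitem[BL]{BL} W. Browder and G. R. Livesay, \emph{Fixed point free involutions on homotopy spheres}, Bull. Amer. Math. Soc. 73 (1967).

\bibitem[Ch]{Ch} T. A. Chapman, \emph{Topological invariance of Whitehead torsion}, Amer. J. Math. 96 (1974).

\bibitem[CR]{CR} M. Crabb and A. Ranicki, \emph{The geometric Hopf invariant and surgery theory}, Springer, 2017.

\bibitem[Dw]{Dw} W. G. Dwyer, \emph{Twisted homological stability for general linear groups}, Ann. of Math. 111 (1980).

\bibitem[EKS]{EKS} T. Ekholm, T. Kragh and I. Smith, \emph{Lagrangian exotic spheres}, J. Topol. Anal. 8 (2016).

\bibitem[FQ]{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton Univ. Press, 1990.

\bibitem[HS]{HS} W.-C. Hsiang and J. Shaneson, \emph{Fake tori, the annulus conjecture, and the conjectures of Kirby}, Proc. Nat. Acad. Sci. U.S.A. 62 (1969).

\bibitem[Jin]{Jin} X. Jin, \emph{Microlocal sheaf categories and the $J$-homomorphism}, arXiv preprint, 2020.

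\bibitem[KM]{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963).

\bibitem[KS]{KS} R. Kirby and L. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, 1977.

\bibitem[Kr1]{Kr1} T. Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, Geom. Topol. 17 (2013).

\bibitem[Kr2]{Kr2} T. Kragh, \emph{Generating functions in $\bR^{2n}$ and the Hatcher--Waldhausen map}, arXiv preprint, 2018.

\bibitem[LM]{LM} G. Laures and J. McClure, \emph{Multiplicative properties of Quinn spectra}, Forum Math. 26 (2014).

\bibitem[OAI]{OAI} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, 2026, github.com/openai/math.

\bibitem[PS]{PS} N. Porcelli and I. Smith, \emph{Bordism of flow modules and exact Lagrangians}, arXiv preprint, 2024.

\bibitem[Qu]{Qu} F. Quinn, \emph{A geometric formulation of surgery}, in: Topology of manifolds, Markham, 1970.

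\bibitem[Ra1]{Ra1} A. Ranicki, \emph{The algebraic theory of surgery I, II}, Proc. London Math. Soc. 40 (1980).

\bibitem[Ra2]{Ra2} A. Ranicki, \emph{Exact sequences in the algebraic theory of surgery}, Princeton Univ. Press, 1981.

\bibitem[Ra3]{Ra3} A. Ranicki, \emph{Algebraic $L$-theory and topological manifolds}, Cambridge Univ. Press, 1992.

\bibitem[Ro1]{Ro1} J. Rognes, \emph{Two-primary algebraic $K$-theory of pointed spaces}, Topology 41 (2002).

\bibitem[Ro2]{Ro2} J. Rognes, \emph{The smooth Whitehead spectrum of a point at odd regular primes}, Geom. Topol. 7 (2003).

\bibitem[Wa]{Wa} F. Waldhausen, \emph{Algebraic $K$-theory of spaces, a manifold approach}, in: Current trends in algebraic topology, CMS Conf. Proc. 2, 1982.

\bibitem[WJR]{WJR} F. Waldhausen, B. Jahren and J. Rognes, \emph{Spaces of PL manifolds and categories of simple maps}, Ann. of Math. Studies 186, 2013.

\bibitem[Wall]{Wall} C. T. C. Wall, \emph{Surgery on compact manifolds}, second edition, Amer. Math. Soc., 1999.

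\end{thebibliography}

\end{document}
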